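\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{defi}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dist}{\operatorname{d}}
\newcommand{\reg}{\mathrm{reg}}

\title{Abelian groups in flat tori and Wasserstein spaces:\\
a characterization with sharp bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which translation invariant metrics on abelian groups have all their finite subsets embedded with bounded distortion in quadratic Wasserstein spaces over Euclidean spaces. Examples of invariant metrics are word metrics, quotients of the Hamming cube by linear codes and snowflakes of Banach spaces. Up to a factor of $15$, the optimal distortion is the best constant in an explicit family of inequalities with integer coefficients, and flat tori suffice as targets. We apply this criterion in two settings. Every invariant metric on an abelian group of order $n$ embeds into a flat torus with distortion at most $7\sqrt{\log n}$. This order is optimal among all nonnegatively curved targets, while Euclidean targets can require order $\log n$. For a Banach space, the critical snowflake exponent is $1/(2-\theta)$, where $\theta$ is its index in Pisier's scale of $\theta$-Hilbertian spaces. For $L_p$ and the Schatten classes, the $s$-snowflake embeds into a nonnegatively curved space exactly when $2s\le\min\{p,p/(p-1)\}$, and then it does so isometrically.
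\end{abstract}

\section{Introduction: Subsets of nonnegatively curved spaces}

A common way to study a metric space is to embed it into a space whose geometry is well understood. For Hilbert space as the target, the subsets are described by explicit quadratic inequalities \citep{schoenberg,llr}, and every metric on $n$ points embeds with distortion $O(\log n)$ \citep{bourgain}. Much less is known for targets of nonnegative curvature in the sense of Alexandrov. Describing their subsets is a longstanding problem of \citet[Section $1.19_+$]{gromov}. Necessary conditions are available \citep{ls,sturm,ohta,lpz}, but there are few methods for constructing embeddings.

The main examples of such targets are quotients of a Hilbert space by a group of isometries. They include flat tori and the Wasserstein spaces $\mathcal P_2(\R^d)$. \citet{zolotov} shows that Wasserstein spaces, compact flat manifolds and several other classes contain the same finite subsets up to arbitrarily small distortion, and asks for an intrinsic description of these subsets. We give one, in the bi-Lipschitz sense, for translation invariant metrics on abelian groups.

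\citet{ann} prove that the square root of every finite metric embeds almost isometrically into $\mathcal P_2(\R^3)$. They also show that some $n$-point metrics need distortion of order $\sqrt{\log n}$ in this space, and ask whether this order always suffices. Their construction gives this bound when the ratio of the largest to the smallest distance is $O(\log n)$. Without such a restriction, the best bound known to us is Bourgain's $O(\log n)$, even if the metric is invariant and all nonnegatively curved targets are allowed. For Euclidean targets, invariance does not improve Bourgain's bound \citep{kn}. We obtain the optimal order $\sqrt{\log n}$ for all invariant metrics on finite abelian groups, with a flat torus or $\mathcal P_2(\R^d)$ as target. The dimension $d$ is unrestricted throughout the paper.

A second natural family consists of the snowflakes $X^s=(X,\|x-y\|^s)$, $0<s\le1$, of a Banach space $X$. The theorem of \citet{ann} covers $s\le1/2$. For $p\le2$, the $p/2$-snowflake of $L_p$ is Hilbertian \citep{schoenberg}, whereas for $p>2$ no snowflake of $L_p$ embeds into Hilbert space \citep{jr}. In the latter case we know of no earlier embedding into nonnegative curvature with $s>1/2$. The argument by which \citet{sz} determine the scale of metric cotype rules out $s>p/(2p-2)$. We show that this exponent is attained isometrically. For Wasserstein targets, we identify the critical exponent of every Banach space in terms of the interpolation scale of \citet{pisier}.

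Section \ref{sec:quot} introduces the criterion and states the characterization. Section \ref{sec:finite} treats finite groups, Section \ref{sec:snow} treats Banach spaces, and Section \ref{sec:concl} discusses the scope of the results. The proofs are collected in Appendix \ref{sec:proofs}.

\section{Hilbert quotients and the special role of flat tori}\label{sec:quot}

Throughout, $A$ is a nontrivial abelian group with a translation invariant metric, written $|x-y|$. Logarithms are natural.

\subsection{Targets and distortions}

\begin{defi}[Hilbert quotient]
Let $G$ be a group of affine isometries of a real Hilbert space $H$. The \emph{Hilbert quotient} $H/G$ carries the distance
\[
\dist([p],[q])=\inf_{g\in G}\|p-gq\|,
\]
with points at distance zero identified. If $G$ is an additive subgroup $\Lambda\subset H$ acting by translations, we call $H/\Lambda$ a \emph{Hilbert torus}.
\end{defi}

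A flat torus is the case of a full rank lattice in finite dimension. The space $\mathcal P_2(\R^d)$ is the quotient of $L_2([0,1];\R^d)$ by the measure preserving bijections of $[0,1]$.

Nonnegatively curved Alexandrov spaces satisfy the inequality
\begin{equation}\label{eq:lss}
\E\dist(Z,Z')^2\le2\,\E\dist(Z,o)^2
\end{equation}
for every point $o$ and all independent, identically distributed (i.i.d.), finitely supported $Z,Z'$ \citep{ls,sturm}. So do Hilbert quotients: choose representatives of the values of $Z$ that almost realize their distances to a fixed representative of $o$, and apply \eqref{eq:lss} in $H$.

\begin{defi}[Distortion]
The distortion of $A$ in a class of metric spaces is the infimum of those $K$ for which every finite $V\subset A$ has a map $f$ into a member of the class with
\[
|x-y|\le\dist(f(x),f(y))\le K|x-y|\qquad(x,y\in V).
\]
We write $c_+(A)$, $c_Q(A)$, $c_W(A)$ and $c_T(A)$ when the class consists, respectively, of all spaces satisfying \eqref{eq:lss}, all Hilbert quotients, all spaces $\mathcal P_2(\R^d)$, and all flat tori.
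\end{defi}

Finite subsets of compact flat manifolds embed into the spaces $\mathcal P_2(\R^d)$ with distortion arbitrarily close to one \citep[Theorem 1]{zolotov}. Therefore
\begin{equation}\label{eq:chain}
c_+(A)\le c_Q(A)\le c_W(A)\le c_T(A).
\end{equation}
The distortion in nonnegatively curved Alexandrov spaces lies between $c_+(A)$ and $c_T(A)$. Ultralimits of flat tori are complete geodesic spaces of nonnegative curvature \citep{akp}, so all of $A$ embeds into one such space with distortion at most $c_T(A)$.

The next lemma records the consequences of \eqref{eq:lss} that we need. The averaging in i) is used by \citet{sz}, and ii) follows the doubling argument of \citet{ohta}.

\begin{lemma}[Averaging and type]\label{lem:type}
Let $K>c_+(A)$ and $x_1,\dots,x_k\in A$, and put $\pi z=\sum_jz_jx_j$ for $z\in\Z^k$.
\begin{enumerate}
\item[i)] There is a function $\psi$ on $\Z^k$ with $|\pi z|^2\le\psi(z)\le K^2|\pi z|^2$ such that $\E\psi(Z-Z')\le2\,\E\psi(Z)$ for all i.i.d.\ finitely supported $Z,Z'$.
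\item[ii)] For independent uniform signs $\varepsilon_j$, we have $\E|\sum_j\varepsilon_jx_j|^2\le5K^2\sum_j|x_j|^2$.
\end{enumerate}
\end{lemma}

\subsection{A criterion with integer coefficients}

By a theorem of \citet{kwapien}, a Banach space $X$ is isomorphic to a Hilbert space exactly when the matrices that are contractions on $\ell_2$ are uniformly bounded on $\ell_2(X)$. Only integer matrices act on a group, which suggests the following definition.

\begin{defi}[Integer Bessel constant]
A \emph{Bessel system} consists of finitely many rows $z_i=(z_{ij})_j\in\Z^k$ and weights $a_i,c_j\ge0$ such that
\begin{equation}\label{eq:bessel}
\sum_ia_i\Big(\sum_jz_{ij}t_j\Big)^2\le\sum_jc_jt_j^2\qquad(t\in\R^k).
\end{equation}
We let $\beta(A)\in[1,\infty]$ be the least $K$ such that
\begin{equation}\label{eq:beta}
\sum_ia_i\Big|\sum_jz_{ij}x_j\Big|^2\le K^2\sum_jc_j|x_j|^2
\end{equation}
for every Bessel system and all $x_1,\dots,x_k\in A$.
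\end{defi}

Two observations are used repeatedly. First, \eqref{eq:bessel} extends coordinatewise to vectors $t_j$ in a Hilbert space. Second, integrality gives an $\ell_1$ bound, since taking $t=e_j$ shows that
\begin{equation}\label{eq:l1}
\sum_ia_i|z_{ij}|\le\sum_ia_iz_{ij}^2\le c_j.
\end{equation}
When checking \eqref{eq:beta}, we may delete rows and columns so that all $a_i$, $c_j$, $x_j$ and $z_i$ are nonzero.

\begin{theorem}[Characterization]\label{thm:char}
\leavevmode
\begin{enumerate}
\item[i)] $\beta(A)$ is the least $K$ for which there is a homomorphism $u$ from $A$ to a Hilbert torus with $|x|\le\dist(u(x),0)\le K|x|$ for all $x\in A$. If $A$ is finite, then for every $K>\beta(A)$ the target can be taken to be a flat torus.
\item[ii)] We have
\[
c_Q(A)\le c_W(A)\le c_T(A)\le\beta(A)\le15\,c_Q(A).
\]
\end{enumerate}
\end{theorem}

The proof is given in Appendices \ref{pf:dual} and \ref{pf:conv}. The last inequality assumes no equivariance of the embeddings and no commutativity of the isometry groups. Thus an arbitrary embedding of $A$ into a Hilbert quotient can be replaced by a homomorphism into a quotient by translations, at the cost of a universal factor.

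\section{Finite abelian groups}\label{sec:finite}

John's theorem places every $d$-dimensional normed space within distortion $\sqrt d$ of a Euclidean space. The following result is an analogue for finite groups, with $\log n$ in the role of the dimension.

\begin{theorem}[Optimal distortion]\label{thm:john}
If $A$ has order $n$, then $\beta(A)\le\sqrt{37\log n}$. Hence $A$ embeds with distortion at most $7\sqrt{\log n}$ into a flat torus, by a homomorphism, and into some $\mathcal P_2(\R^d)$. For the Hamming cube of order $n=2^k$, we have $c_+(A)\ge\sqrt{k/5}$.
\end{theorem}

The bound does not depend on the number of generators or on the range of the distances. The proof, in Appendix \ref{pf:john}, uses the weights $c_j$ of a Bessel system as the jump rates of a random walk. We smooth the function $|\cdot|$ with this walk. Its increments then become Hilbert space inner products up to a controlled error, so that \eqref{eq:bessel} applies. The total cost over all scales is bounded in terms of the entropy of the walk, which is at most $\log n$.

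\section{Snowflakes of Banach spaces}\label{sec:snow}

We now take $A=X^s$, the additive group of a nonzero complex Banach space with $|x|=\|x\|^s$. Following \citet{pisier}, a finite dimensional space is $\theta$-Euclidean if it is obtained by complex interpolation, at the centre of the disc, of a family of norms on the circle that are Hilbertian on a set of normalized measure at least $\theta$. Ultraproducts of $\theta$-Euclidean spaces are called \emph{$\theta$-Hilbertian}. A subquotient is a subspace of a quotient.

\begin{theorem}[Isometric embedding]\label{thm:iso}
Let $0<\theta<1$. Suppose that $X$ is a complex interpolation space $(X_0,H)_\theta$ with $H$ a Hilbert space, or a subquotient of a $\theta$-Hilbertian space. Then $X^s$ is isometric to a subgroup of a Hilbert torus for all $0<s\le1/(2-\theta)$. For $s\le1/2$, this holds for every Banach space.
\end{theorem}

There is a converse. Let $\theta(X)$ be the supremum of those $\theta\in(0,1)$ for which $X$ is isomorphic to a subquotient of a $\theta$-Hilbertian space, with $\theta(X)=0$ if there are none.

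\begin{theorem}[Critical exponent]\label{thm:crit}
For every complex Banach space $X\neq\{0\}$,
\[
\sup\{s\in(0,1]:c_W(X^s)<\infty\}=\frac1{2-\theta(X)}.
\]
The same holds with $c_Q$ or $c_T$ in place of $c_W$.
\end{theorem}

The linear invariant $\theta(X)$ therefore has a purely metric description. For the classical spaces we can also decide the endpoint and allow all nonnegatively curved targets.

\begin{cor}[Lebesgue spaces and Schatten classes]\label{cor:lp}
Let $1<p<\infty$, let $X$ be an infinite dimensional $L_p$ space or the Schatten class $S_p$, and put
\[
s_p=\tfrac12\min\Big\{p,\frac p{p-1}\Big\}.
\]
For $0<s\le s_p$, the space $X^s$ embeds isometrically into a Hilbert torus and into an Alexandrov space of nonnegative curvature. For $s_p<s\le1$, we have $c_+(X^s)=\infty$.
\end{cor}

The number $s_p$ is known as the largest exponent for which H\"older maps from subsets of $L_p$ to Hilbert space always extend with the same constant \citep{ww}. Corollary \ref{cor:lp} exhibits this extension property as a case of the Kirszbraun theorem of \citet{ls}. The proofs for this section are in Appendices \ref{pf:iso}--\ref{pf:lp}.

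\section{Conclusion and Outlook}\label{sec:concl}

For invariant metrics on abelian groups, the inequalities \eqref{eq:beta} determine the distortion in Wasserstein spaces, flat tori and general Hilbert quotients up to a universal factor. They give the optimal distortion for finite groups and the critical snowflake exponent of every Banach space.

The results have two limits. First, Theorem \ref{thm:john} gives the bound asked for by \citet{ann} only for invariant metrics and with unrestricted dimension. We make no claim about arbitrary $n$-point metrics or about the fixed target $\mathcal P_2(\R^3)$. Second, the lower bounds in Theorem \ref{thm:john} and Corollary \ref{cor:lp} hold in all nonnegatively curved spaces, but we prove the necessity of the full criterion only for Hilbert quotients. It would be interesting to know whether $\beta(A)$ must be finite whenever $A$ embeds into an arbitrary Alexandrov space of nonnegative curvature.

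\appendix
\section{Proofs}\label{sec:proofs}

Whenever $x_1,\dots,x_k\in A$ are fixed, we write
\[
\pi z=\sum_jz_jx_j,\qquad\tau(z)=\sum_j|z_j|\,|x_j|^2\qquad(z\in\Z^k).
\]
By \eqref{eq:l1}, every Bessel system satisfies
\begin{equation}\label{eq:tau}
\sum_ia_i\tau(z_i)\le\sum_jc_j|x_j|^2.
\end{equation}
Put $x_{-j}=-x_j$ and $e_{-j}=-e_j$. The \emph{letters} of $z$ are the list $j_1,\dots,j_m$ in which each signed index $\operatorname{sgn}(z_j)j$ occurs $|z_j|$ times. With $y_l=x_{j_l}$, we have $\pi z=\sum_ly_l$ and $\tau(z)=\sum_l|y_l|^2$. Finally, $B_N=\{-N,\dots,N\}^k$, and $\lim_\omega$ denotes the limit in $N$ along a fixed free ultrafilter.

\subsection{Proof of Lemma \ref{lem:type}}
\begin{proof}
i) Choose embeddings $f_N$ of $\pi B_{2N}$ with constant $K$ into spaces satisfying \eqref{eq:lss}, and set
\[
\psi(z)=\lim_\omega\frac1{\#B_N}\sum_{v\in B_N}\dist\big(f_N(\pi v+\pi z),f_N(\pi v)\big)^2.
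\]
The bounds on $\psi$ are immediate. Apply \eqref{eq:lss} to $f_N(\pi v+\pi Z)$ with $o=f_N(\pi v)$, and average over $v$. A bounded shift of $B_N$ does not change the limit, so the left side tends to $\E\psi(Z-Z')$.

ii) Let $\delta_t$ be the stationary chain on $\{0,1\}^k$ whose coordinates flip independently at rate one, and let $q(t)=\E\psi(\delta_t-\delta_0)$. By reversibility, $\delta_0$ and $\delta_{2t}$ are i.i.d.\ given $\delta_t$. Thus i) gives $q(2t)\le2q(t)$, and hence
\[
q(t)\le\lim_{l\to\infty}2^lq(2^{-l}t)\le tK^2\sum_j|x_j|^2.
\]
At $t=\frac12\log3$, the coordinates of $\delta_t-\delta_0$ are independent and take each of the values $\pm1$ with probability $1/6$. Colouring the coordinates independently with three colours writes $\varepsilon$ as a sum of three vectors with this law. The triangle inequality now gives the claim, since $\frac92\log3<5$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:char} i) and of $c_T\le\beta$}\label{pf:dual}
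We present $A$ as a quotient of a free abelian group, as \citet{gp} do inside $\ell_1$. The Euclidean structure on that group is found by semidefinite duality, in the manner of \citet{llr}.

\begin{proof}
Let $K=\beta(A)<\infty$. For finite $S\subset A\setminus\{0\}$, write $\pi z=\sum_{x\in S}z_xx$. Let $\mathcal Q$ be the compact convex set of positive semidefinite forms $Q$ on $\R^S$ with $Q(e_x)\le K^2|x|^2$ for all $x\in S$. We claim that some $Q\in\mathcal Q$ satisfies
\begin{equation}\label{eq:Q}
Q(z)\ge|\pi z|^2\qquad(z\in\Z^S).
\end{equation}
By compactness, it suffices to treat finitely many vectors $z_i$. For a probability vector $(a_i)$, semidefinite duality gives
\[
\max_{Q\in\mathcal Q}\sum_ia_iQ(z_i)
=\min\Big\{K^2\sum_{x\in S}c_x|x|^2:\operatorname{diag}(c)\succeq\sum_ia_iz_iz_i^\top\Big\}.
\]
There is no duality gap, because a small multiple of the identity is strictly feasible on the left. The constraint on the right is \eqref{eq:bessel}, so the minimum is at least $\sum_ia_i|\pi z_i|^2$. The minimax theorem now gives one $Q$ that works for all $i$, which proves the claim.

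Letting $S$ increase and using Tychonoff's theorem, we obtain a positive semidefinite kernel on $A\setminus\{0\}$. It is the Gram matrix of vectors $h_x$ in a Hilbert space $H$ with
\[
\|h_x\|\le K|x|,\qquad\Big\|\sum_xz_xh_x\Big\|\ge|\pi z|
\]
for all finitely supported integer $z$. Put $h_0=0$ and $\Lambda=\{\sum_xz_xh_x:\pi z=0\}$. Since $h_x+h_y-h_{x+y}\in\Lambda$, the map $u(x)=h_x+\Lambda$ is a homomorphism. The two displayed bounds give $|x|\le\dist(u(x),0)\le K|x|$.

Conversely, given such a homomorphism, choose representatives of $u(x_j)$ of almost minimal norm. Applying \eqref{eq:bessel} to them gives \eqref{eq:beta}.

For finite $V\subset A$, translate so that $0\in V$ and take $S=(V-V)\setminus\{0\}$. Make the form in \eqref{eq:Q} positive definite by adding $\eta\sum_xz_x^2$, and let $\Lambda=\{z\in\Z^S:\pi z=0\}$. With $e_0=0$, the map $x\mapsto e_x+\Lambda$ embeds $V$ into $\R^S/\Lambda$ with distortion at most $K+o(1)$ as $\eta\to0$. This quotient is the product of a flat torus and a Euclidean space. Dividing the Euclidean factor by a sufficiently dilated lattice preserves the finitely many distances, so $c_T(A)\le K$. If $V=A$ is finite, then $\Lambda$ already has full rank and the map is a homomorphism.
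\end{proof}

\subsection{Proof of Theorem \ref{thm:char} ii)}\label{pf:conv}
By \eqref{eq:chain} and Appendix \ref{pf:dual}, it remains to show $\beta(A)\le15c_Q(A)$. Step 2 below is a resolvent and martingale decomposition of the kind introduced by \citet{kv}. Step 3 is an explicit instance of writing a centred variable as a sum of symmetric ones \citep{rs}.

\begin{proof}
Fix $K>c_Q(A)$ and nonzero $x_1,\dots,x_k\in A$.

\emph{Step 1: aligning representatives.} Embed $\pi B_{2N}$ into some $H_N/G_N$ with a constant smaller than $K$. We suppress the index $N$ where possible. Let $p_v\in H_N$ represent the image of $\pi v$. For $v,v+e_j\in B_{2N}$ with $j>0$, choose $g_{v,j}\in G_N$ with
\[
\|g_{v,j}p_{v+e_j}-p_v\|\le K|x_j|,
\]
and put $g_{v+e_j,-j}=g_{v,j}^{-1}$. For a signed index $j$, let $R_{v,j}$ be the linear part of $g_{v,j}$ and let $b_j(v)=g_{v,j}p_{v+e_j}-p_v$. On all other edges of $\Z^k$, set $R_{v,j}=I$ and $b_j(v)=0$.

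Consider the uniformly bounded families $\xi=(\xi_N(v))$ with $\xi_N(v)\in H_N$ for $v\in\Z^k$, and give them the seminorm
\[
\|\xi\|^2=\lim_\omega\frac1{\#B_N}\sum_{v\in B_N}\|\xi_N(v)\|^2.
\]
On the associated Hilbert space, $(U_j\xi)(v)=R_{v,j}\xi(v+e_j)$ defines orthogonal operators, and
\[
U_{-j}=U_j^{-1},\qquad b_{-j}=-U_j^{-1}b_j,\qquad\|b_j\|\le K|x_j|.
\]
For a word $w=(i_1,\dots,i_q)$ in the signed indices, put
\[
U_w=U_{i_1}\cdots U_{i_q},\qquad b_w=\sum_{l=1}^qU_{i_1}\cdots U_{i_{l-1}}b_{i_l}.
\]
For $v\in B_N$ and $N\ge q$, the sum telescopes to $b_w(v)=gp_{v'}-p_v$. Here $v'=v+\sum_le_{i_l}$, and $g\in G_N$ is the product of the chosen isometries along the path. Consequently
\begin{equation}\label{eq:word}
\|b_w\|\ge|x_{i_1}+\dots+x_{i_q}|.
\end{equation}
Define $\mu_j=\frac12(b_j+U_j^{-1}b_j)$. Then $\mu_{-j}=-\mu_j$ and $\|\mu_j\|\le K|x_j|$.

\emph{Step 2: a random word.} Fix $z\in\Z^k$ with letters $j_1,\dots,j_m$, and put
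\[
D=\Big\|\sum_jz_j\mu_j\Big\|,\qquad\sigma^2=K^2\tau(z),\qquad W^2=D^2+\sigma^2.
\]
The bounded operator $\mathcal L=\sum_l(U_{j_l}-I)$ satisfies $-2\langle\mathcal L\xi,\xi\rangle=\sum_l\|U_{j_l}\xi-\xi\|^2$. We can therefore solve $\xi-\mathcal L\xi=\sum_lb_{j_l}$. Let $J=\sum_l\|U_{j_l}\xi-\xi\|^2$ for this solution. Since $\langle b_j-\mu_j,\xi\rangle=\frac12\langle b_j,\xi-U_j\xi\rangle$, pairing the equation with $\xi$ gives
\[
\|\xi\|^2+\tfrac12J\le D\|\xi\|+\tfrac12\sigma\sqrt J.
\]
It follows that $2\|\xi\|^2+J\le2D^2+\sigma^2\le2W^2$.

Starting from the empty word, build $w_t$ by appending each of the $m$ letters at rate one, independently. When $j_l$ is appended to $w$, the quantity $b_w+U_w\xi-\xi$ changes by $U_w(b_{j_l}+U_{j_l}\xi-\xi)$. These $m$ possible changes sum to $U_w\xi$. Hence
\[
M_t=b_{w_t}+U_{w_t}\xi-\xi-\int_0^tU_{w_u}\xi\,du
\]
is a martingale, and $\E\|M_1\|^2=\sum_l\|b_{j_l}+U_{j_l}\xi-\xi\|^2\le(\sigma+\sqrt J)^2$. The numbers $N_l$ of uses of the letters up to time one are independent Poisson variables of mean one. By \eqref{eq:word},
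\begin{equation}\label{eq:six}
\Big(\E\Big|\sum_lN_ly_l\Big|^2\Big)^{1/2}\le\sigma+\sqrt J+3\|\xi\|\le6W.
\end{equation}

\emph{Step 3: removing the randomness.} Let $P$ be Poisson of mean one. Given $P$, let $\zeta,\zeta''$ be independent and uniform on $\{0,\dots,P\}$. Put $\zeta'=\zeta-1$ if $\zeta\ge1$, and $\zeta'=P$ otherwise. For $q\ge0$ we have $\Pr(\zeta'-\zeta=q)=e^{-1}/(q+1)!$, and the only other value is $-1$. Thus $N_l-1$ has the law of
\[
(\zeta'-\zeta'')+(\zeta''-\zeta).
\]
Both summands are symmetric, with second moment $\E[P(P+2)]/6=2/3$. Take independent copies of this construction for the different $l$. Apply Lemma \ref{lem:type} ii) to each of the two resulting sums, conditionally on the absolute values of its coefficients. This gives
\[
\Big(\E\Big|\sum_l(N_l-1)y_l\Big|^2\Big)^{1/2}\le2\sqrt{10/3}\,\sigma\le4W.
\]
Together with \eqref{eq:six}, we obtain
\[
|\pi z|^2\le100\Big(\Big\|\sum_jz_j\mu_j\Big\|^2+K^2\tau(z)\Big).
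\]
The vectors $\mu_j$ do not depend on $z$. Summing over the rows of a Bessel system and using \eqref{eq:bessel} and \eqref{eq:tau} gives $\beta(A)\le\sqrt{200}\,K\le15K$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:john}}\label{pf:john}
The use of entropy to control gradients of a heat kernel in Step 1 is a known method; see \citet{ek} and \citet{bdky}.

\begin{proof}
For the Hamming cube, Lemma \ref{lem:type} ii) applied to the standard generators reads $k^2\le5K^2k$. This is the lower bound.

For the upper bound, fix a Bessel system with positive weights and nonzero rows, and nonzero $x_1,\dots,x_k\in A$. Rescale the weights so that $\sum_jc_j|x_j|^2=1$. Passing to a subgroup, we may assume that the $x_j$ generate $A$ and that $\#A\le n$.

\emph{Step 1: entropy and variance.} Let $Y_t$ be the walk started at $0$ with generator
\[
L\varphi(x)=\sum_jc_j\big(\varphi(x+x_j)+\varphi(x-x_j)-2\varphi(x)\big).
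\]
Let $P_t$ be its semigroup and $\nu_t$ its law, which is positive for $t>0$. In $\ell_2(A)$, put $f_t=\sqrt{\nu_t}$ and
\[
h_y(t)=\|f_t(\cdot+y)-f_t\|,\qquad w_y(t)=f_t(\cdot-y)-f_t(\cdot+y)\qquad(y\in A).
\]
Then $h_{-y}=h_y\le\sqrt2$, $w_{-y}=-w_y$, $\|w_y\|\le2h_y$ and $\langle f_t,w_y\rangle=0$. Let $I(t)=\sum_jc_jh_{x_j}(t)^2$. The Shannon entropy of $\nu_t$ has derivative
\[
\sum_jc_j\sum_{v\in A}\big(\nu_t(v+x_j)-\nu_t(v)\big)\log\frac{\nu_t(v+x_j)}{\nu_t(v)}\ge4I(t),
\]
because $(a-b)\log(a/b)\ge4(\sqrt a-\sqrt b)^2$. The entropy lies in $[0,\log n]$, so
\begin{equation}\label{eq:ent}
\int_0^\infty I(t)\,dt\le\tfrac14\log n.
\end{equation}
If $\varphi$ is $1$-Lipschitz, then so is each $P_u\varphi$, by translation invariance. For $1$-Lipschitz $g$, we have $\Gamma(g):=L(g^2)-2gLg\le2\sum_jc_j|x_j|^2=2$. Therefore
\begin{equation}\label{eq:var}
\operatorname{Var}\varphi(Y_t)=\int_0^t\E\,\Gamma(P_{t-u}\varphi)(Y_u)\,du\le2t.
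\end{equation}

\emph{Step 2: the smoothed distance.} Fix $t>0$ and omit it from the notation. Let $F(x)=\E|x+Y_t|$, so that $|x|\le F(x)+F(0)$. For fixed $x$, write $\varphi(v)=|x+v|$. Summation by parts gives
\[
F(x+y)+F(x-y)-2F(x)=\sum_v\big(\varphi(v+y)-\varphi(v)\big)\big(\nu(v)-\nu(v+y)\big).
\]
Since $\|\nu-\nu(\cdot+y)\|_1\le2h_y$, we obtain
\begin{equation}\label{eq:second}
|F(x+y)+F(x-y)-2F(x)|\le2|y|h_y.
\end{equation}
In particular, $\frac d{dt}\E|Y_t|=LF(0)\le2\sqrt{I(t)}$. By \eqref{eq:ent} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:radius}
F(0)\le\sqrt{t\log n}.
\end{equation}
With $f_\pm=f(\cdot\pm y)$, we have $f_-^2-f_+^2=2fw_y+(f_--f)^2-(f_+-f)^2$. Summing this against $\varphi$ yields
\[
F(x+y)-F(x-y)=2\langle\varphi f,w_y\rangle+\sum_v\big(\varphi(v+y)-\varphi(v)\big)\big(f(v+y)-f(v)\big)^2.
\]
The last sum is at most $|y|h_y^2\le2|y|h_y$. As $\langle f,w_y\rangle=0$, we may replace $\varphi f$ by $g_x=(\varphi-F(x))f$, and \eqref{eq:var} gives $\|g_x\|\le\sqrt{2t}$. Combining this with \eqref{eq:second}, we get
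\begin{equation}\label{eq:first}
F(x+y)-F(x)\le\langle g_x,w_y\rangle+2|y|h_y.
\end{equation}

\emph{Step 3: a single row.} Fix $z\ne0$, with $y_1,\dots,y_m$ as at the start of the appendix, and put
\[
D=\Big\|\sum_jz_jw_{x_j}\Big\|=\Big\|\sum_lw_{y_l}\Big\|,\qquad R=\sum_l|y_l|h_{y_l}.
\]
Run a second walk from $0$ that jumps by each $y_l$ at rate one. At time one it is at $Z=\sum_lN_ly_l$, where the $N_l$ are independent Poisson variables of mean one. By \eqref{eq:first}, its generator applied to $F$ is everywhere at most $\sqrt{2t}\,D+2R$. Thus
\[
\E|Z|\le\E F(Z)+F(0)\le2F(0)+\sqrt{2t}\,D+2R.
\]
Next, summing \eqref{eq:second} twice gives, for every integer $q$,
\[
F(x+qy)\le F(x)+q\big(F(x+y)-F(x)\big)+q(q-1)|y|h_y.
\]
For $q=N_l-1$ we have $\E q=0$ and $\E q(q-1)=1$. Adding the independent terms $(N_l-1)y_l$ one at a time shows that $\E F(Z-\pi z)\le F(0)+R$. Hence $\E|Z-\pi z|\le2F(0)+R$. The triangle inequality and \eqref{eq:radius} give
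\[
|\pi z|\le4\sqrt{t\log n}+\sqrt{2t}\,D+3R.
\]
Since $R^2\le\tau(z)\sum_j|z_j|h_{x_j}^2$, it follows that for every $t>0$,
\[
|\pi z|^2\le48\,t\log n+6t\Big\|\sum_jz_jw_{x_j}(t)\Big\|^2+27\,\tau(z)\sum_j|z_j|h_{x_j}(t)^2.
\]

\emph{Step 4: all rows.} Average the last inequality over $0<t<\tau(z)$ and enlarge the range of integration. This gives
\[
|\pi z|^2\le24\,\tau(z)\log n+\int_0^\infty\Big(6\Big\|\sum_jz_jw_{x_j}(t)\Big\|^2+27\sum_j|z_j|h_{x_j}(t)^2\Big)dt.
\]
Now sum over the rows with the weights $a_i$. The three terms are bounded by means of \eqref{eq:tau}, \eqref{eq:bessel} and \eqref{eq:l1}, respectively. With $\|w_y\|\le2h_y$ and \eqref{eq:ent}, we conclude that
\[
\sum_ia_i|\pi z_i|^2\le24\log n+51\int_0^\infty I(t)\,dt\le37\log n.
\]
The embeddings follow from Theorem \ref{thm:char}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:iso}}\label{pf:iso}
Let $B(\ell_p^n)$ denote the $n\times n$ matrices with the operator norm on $\ell_p^n$. Let $B_\reg(\ell_2^n)$ denote the same matrices with the norm $\|T\|_\reg=\|(|T_{ij}|)\|_{B(\ell_2^n)}$. We use two results of \citet{pisier}, for $0<\theta<1$ and $r=2/(2-\theta)$.
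\begin{enumerate}
\item[(P1)] If $X$ is a subquotient of a $\theta$-Hilbertian space, then every matrix in the unit ball of $(B(\ell_1^n),B(\ell_2^n))_\theta$ is a contraction on $\ell_r^n(X)$.
\item[(P2)] If the matrices in the unit ball of $(B_\reg(\ell_2^n),B(\ell_2^n))_\theta$ are bounded on $\ell_2^n(X)$ by a constant independent of $n$, then $X$ is isomorphic to a subquotient of a $\theta$-Hilbertian space.
\end{enumerate}

\begin{proof}
By Theorem \ref{thm:char} i), we must show $\beta(X^s)=1$. For a Bessel system with positive weights, this means
\begin{equation}\label{eq:rt}
\sum_ia_i\Big\|\sum_jz_{ij}x_j\Big\|^{2s}\le\sum_jc_j\|x_j\|^{2s}.
\end{equation}
For $2s\le1$, this follows in every Banach space from \eqref{eq:l1} and the subadditivity of $\|\cdot\|^{2s}$. For $2s=2$, it holds in every Hilbert space by \eqref{eq:bessel}. If $X=(X_0,H)_\theta$, the vector valued Riesz--Thorin theorem \citep[Theorems 4.1.2 and 5.1.2]{bl} therefore gives \eqref{eq:rt} for $2s=r$.

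For a subquotient of a $\theta$-Hilbertian space, consider the analytic family of matrices
\[
T(\zeta)_{ij}=a_i^{1-\zeta/2}z_{ij}c_j^{\zeta/2-1},\qquad0\le\operatorname{Re}\zeta\le1,
\]
padded with zeros to be square. By \eqref{eq:l1}, it is contractive on $\ell_1$ when $\operatorname{Re}\zeta=0$. By \eqref{eq:bessel}, it is contractive on $\ell_2$ when $\operatorname{Re}\zeta=1$. Applying (P1) to $T(\theta)$ again gives \eqref{eq:rt} for $2s=r$.

In both cases, the range $1<2s<r$ follows by interpolating between the exponents $1$ and $r$ with $X$ fixed.
\end{proof}

\subsection{Proof of Theorem \ref{thm:crit}}\label{pf:crit}
\begin{proof}
By Theorem \ref{thm:char}, the quantities $c_Q$, $c_W$, $c_T$ and $\beta$ are finite simultaneously, and their finiteness is preserved by isomorphisms of $X$. Theorem \ref{thm:iso} thus shows that the supremum is at least $1/(2-\theta(X))$.

Conversely, let $s\in(\frac12,1]$ and $K=\beta(X^s)<\infty$. Put $r=2s$ and $\alpha=2-1/s$. We must show $\theta(X)\ge\alpha$.

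Let $T$ be a real matrix with $\|T\|_\reg=1$ and with operator norm $\epsilon$ on $\ell_2^n$, and put $M=\epsilon^{-2}$. For $x\in\ell_2^n(X)$, define
\[
\xi_i=\|(Tx)_i\|,\qquad\eta_j=\sum_i\xi_i|T_{ij}|,
\]
so that $\|\eta\|_2\le\|\xi\|_2$. Discard the indices $i$ with $\xi_i=0$, and then the indices $j$ with $\eta_j=0$, whose columns vanish on the remaining rows. Let $z_{ij}$ be $\operatorname{sgn}(T_{ij})$ times a Poisson variable of mean $M|T_{ij}|\eta_j/\xi_i$, with all these variables independent. Separating means and variances, we find for real $t_j$ that
\[
\sum_i\xi_i^2\,\E\Big(\sum_jz_{ij}t_j\Big)^2
=M^2\sum_i\Big(\sum_jT_{ij}\eta_jt_j\Big)^2+M\sum_j\eta_j^2t_j^2
\le2M\sum_j\eta_j^2t_j^2.
\]
Regard each possible value of the $i$-th row as a separate row, with weight $\xi_i^2$ times its probability. Every finite set of these rows is a Bessel system with $c_j=2M\eta_j^2$. We apply \eqref{eq:beta} to the vectors $x_j/\eta_j$ and pass to the limit. The mean of $\sum_jz_{ij}x_j/\eta_j$ is $M(Tx)_i/\xi_i$, which has norm $M$. The inequalities of Jensen and H\"older therefore give
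\[
M^r\|\xi\|_2^2\le2MK^2\sum_j\eta_j^{2-r}\|x_j\|^r\le2MK^2\|\xi\|_2^{2-r}\|x\|_{\ell_2(X)}^r.
\]
Hence $\|Tx\|_{\ell_2(X)}\le(2K^2)^{1/r}\epsilon^\alpha\|x\|_{\ell_2(X)}$. By homogeneity and by splitting into real and imaginary parts, every complex matrix satisfies
\begin{equation}\label{eq:mult}
\|T\|_{\ell_2^n(X)\to\ell_2^n(X)}\le2(2K^2)^{1/r}\,\|T\|_\reg^{1-\alpha}\,\|T\|_{B(\ell_2^n)}^\alpha.
\end{equation}

Let $0<\theta<\alpha'<\alpha$. Since $\|T\|_{B(\ell_2^n)}\le\|T\|_\reg$, inequality \eqref{eq:mult} also holds with $\alpha'$ in place of $\alpha$. Its left side is then bounded by a multiple of the norm of the real interpolation space $(B_\reg,B)_{\alpha',1}$. Because $B_\reg\subset B$ contractively, we have
\[
(B_\reg,B)_\theta\subset(B_\reg,B)_{\theta,\infty}\subset(B_\reg,B)_{\alpha',1}.
\]
All constants here are independent of $n$ \citep[Sections 3.4, 3.5 and 4.7]{bl}. So (P2) applies for every $\theta<\alpha$, and $\theta(X)\ge\alpha$.
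\end{proof}

\subsection{Proof of Corollary \ref{cor:lp}}\label{pf:lp}
\begin{proof}
For $p=2$, the space $X$ is Hilbertian and the claim is classical. For $p\ne2$, we have isometrically $L_p=(L_q,L_2)_\theta$ and $S_p=(S_q,S_2)_\theta$. Here $(q,\theta)=(1,2-2/p)$ if $p<2$, and $(q,\theta)=(\infty,2/p)$ if $p>2$. In both cases $1/(2-\theta)=s_p$. The embeddings follow from Theorem \ref{thm:iso} and, since $c_T(X^s)=1$, from the remark on ultralimits after \eqref{eq:chain}.

Conversely, suppose that $c_+(X^s)<K<\infty$. Let $x_1,\dots,x_k$ be the unit vector basis of an isometric copy of $\ell_p^k$ in $X$. Lemma \ref{lem:type} ii) gives $k^{2s/p}\le5K^2k$ for all $k$, so $2s\le p$.

The second bound uses the dyadic argument of \citet{sz}. Let $k=2^m$. For $0\le l\le m$, let $S_l$ contain each index independently with probability $2^{-l}$, and put $Z_l=2^l\sum_{j\in S_l}\varepsilon_je_j$ with independent uniform signs. If $Z_l'$ has the same support and fresh signs, then $Z_l-Z_l'$ has the law of $Z_{l+1}$. Lemma \ref{lem:type} i), applied conditionally on $S_l$, gives $\E\psi(Z_{l+1})\le2\,\E\psi(Z_l)$. The set $S_m$ is nonempty with probability at least $1/2$, so
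\[
\tfrac12k^{2s}\le\E\psi(Z_m)\le k\,\E\psi(Z_0)\le K^2k^{1+2s/p}.
\]
Letting $k\to\infty$ gives $2s\le p/(p-1)$, and hence $s\le s_p$.
\end{proof}

\end{document}
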